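# Big Cohen–Macaulay algebras and tight closure in characteristic zero, without reduction modulo p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weakly functorial big Cohen–Macaulay algebras in equal characteristic zero directly from resolutions of singularities. They define a canonical closure operation that has the main properties of tight closure and commutes with localization and completion. For ℚ-Gorenstein rings its test ideal is the multiplier ideal. The same method produces big Cohen–Macaulay algebras that disprove a conjecture of Ma and Schwede and answer a question of Dietz and R.G. We also prove that ℚ-Gorenstein pure subrings of log canonical singularities are log canonical.

## 1. Introduction

Rings are commutative ℚ-algebras unless stated otherwise. An algebra $B$ over a Noetherian local ring $(R,\mathfrak m)$ is *big Cohen–Macaulay* (big CM) if $\mathfrak mB\ne B$ and every system of parameters is a $B$-regular sequence. Over any Noetherian $R$, we call $B$ *locally big CM* if each $B_{\mathfrak p}$ is big CM over $R_{\mathfrak p}$.

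### What was known

In characteristic zero, big CM modules [Ho75], big CM algebras [HH92, HH95] and tight closure were all obtained from characteristic $p$. Aschenbrenner and Schoutens [AS] carried out this passage by ultraproducts. Their constructions depend on choices, and they left open independence of these choices, persistence, test elements, F-rationality and F-regularity. Yamaguchi [Ya] later identified ultraproduct test ideals with multiplier ideals for complex varieties.

Within characteristic zero, Roberts [Ro80] showed that $R\Gamma(Y,\mathcal O_Y)$ is a Cohen–Macaulay *complex* when $Y$ is a resolution; see [IMSW, Mu] for excellent rings. Epstein, McDonald, R.G. and Schwede [EMRS] built several closure operations from resolutions. Those known to commute with localization detect rational singularities rather than klt singularities. For the one that detects klt singularities, localization is open. They also record that every known construction of big CM algebras in characteristic zero passes through positive or mixed characteristic.

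### Results

An *alteration* of a domain $R$ is an integral scheme that is projective, surjective and generically finite over $\operatorname{Spec}R$.

**Theorem A.** *There is an explicit contravariant functor $X\mapsto B(X)$ from ℚ-schemes to rings, with a natural map $\Gamma(X,\mathcal O_X)\to B(X)$, such that the following hold for every excellent domain $R$.*

1. *If $Y$ is a regular alteration of $R$, then $B(Y)$ is locally big CM over $R$.*
2. *The direct limit $R^\natural$ of the $B(Y)$ over all alterations is a locally big CM $R^+$-algebra. Every homomorphism $R\to S$ of excellent domains extends to $R^\natural\to S^\natural$.*
3. *The direct limit over birational $Y$ is locally big CM. It involves no choices and is strictly functorial for injective homomorphisms.*

No ring of positive or mixed characteristic enters the proof. Strict functoriality for all local maps is impossible (Example 3.2).

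Let $R$ be Noetherian and let $N\subseteq M$ be arbitrary $R$-modules. Define
$$N^\natural_M=\{u\in M:\ u\mapsto0\text{ in }B(X)\otimes_RM/N\text{ for some projective surjective }X\to\operatorname{Spec}R\}.$$
For an ideal of a domain, $I^\natural=IR^\natural\cap R$.

**Theorem B.**

1. *$\natural$ is a closure operation. It is persistent under all homomorphisms of Noetherian rings, and it descends along finite maps that are surjective on spectra.*
2. *If $R$ is excellent and $R\to S$ is a regular homomorphism of Noetherian rings, then $(S\otimes N)^\natural_{S\otimes M}=S\otimes N^\natural_M$. In particular, $\natural$ commutes with localization and completion.*
3. *Over a regular ring every submodule is closed. In an excellent domain, $I^\natural\subseteq\overline I$, and $\overline{I^{n+k-1}}\subseteq(I^k)^\natural$ if $I$ has $n$ generators and $k\ge1$. For parameters in an excellent local domain, $(x_1,\dots,x_i)^\natural:x_{i+1}=(x_1,\dots,x_i)^\natural$.*
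4. *An excellent local domain with a dualizing complex has rational singularities if and only if one, equivalently every, ideal generated by a system of parameters is closed.*
5. *Let $R$ be an excellent normal domain with a dualizing complex, and put $\tau(R)=\bigcap_I(I:I^\natural)$. Then $\tau(R)N_M^\natural\subseteq N$ for all $N\subseteq M$. The ideal $\tau(R)$ contains every multiplier ideal $\mathcal J(R,\Delta)$, so it is nonzero. If $K_R$ is ℚ-Cartier, then $\tau(R)=\mathcal J(R)$; hence $R$ is klt if and only if every ideal is closed.*
6. *Let $R$ be a complete local domain. Then $z\in I^\natural$ if and only if there are local maps $R\to S\to R'$ of complete local domains, with $R\to R'$ finite and injective, such that $z\in IT$ for every big CM $S$-algebra $T$.*

In characteristic $p$, the condition in (6) describes exactly the plus closure $IR^+\cap R$, by [HH92]. So $\natural$ is the characteristic zero plus closure. By (6), it is also the smallest closure that comes from weakly functorial big CM algebras and descends along finite extensions. We do not claim that it equals the Hochster–Huneke closure.

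In characteristic $p$, any two big CM algebras over a complete local domain map to a common one [Di]. Dietz and R.G. extended this to characteristic zero for algebras dominated by the ultraproducts of [AS], which they call *rational seeds*. They asked whether there are any other seeds [DRG, Question 2.7].

Ma and Schwede call a $d$-dimensional Cohen–Macaulay local ring *BCM-rational* if $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ is injective for every big CM algebra $B$. They conjectured that, for rings essentially of finite type over a field of characteristic zero, this is equivalent to having rational singularities [MS, Conjecture 3.9].

**Theorem C.** *Let $R$ be a Cohen–Macaulay ℕ-graded domain of dimension $d\ge3$, finitely generated over $R_0=\mathbb C$. There is a big CM $\widehat R$-algebra $B$ such that $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ kills every class of degree $\ge-1$. Consequently:*

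1. *The rational singularity $x^3+y^3+z^3+w^3=0$ is not BCM-rational. So the Ma–Schwede conjecture is false.*
2. *Over the third Veronese subring of $\mathbb C[[x,y,z]]$ there are two big CM algebras that map to no common big CM algebra. So not every seed is a rational seed.*

The paper [AS] ends with conjectures on the descent of singularities to pure subrings. Such descent is now known for rational singularities [Bo, Mu] and for klt type [Zh]. Zhuang asked about the log canonical case [Zh, Question 2.11]. This was known when $K_R$ is Cartier [GM], and under extra hypotheses such as a non-klt locus of dimension at most one [TY]. We settle the ℚ-Gorenstein case.

**Theorem D.** *Let $R\subseteq S$ be a pure inclusion of normal domains of finite type over ℂ. Suppose that $(\operatorname{Spec}S,\Delta)$ is log canonical for some effective ℚ-divisor $\Delta$, and that $K_R$ is ℚ-Cartier. Then $\operatorname{Spec}R$ is log canonical.*

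### The method

Hochster's modifications start from a ring and improve its depth. The difficulty is to keep $\mathfrak mB\neq B$, and this is where Frobenius is used. We start from a differential graded algebra that already has the right depth, and we remove its higher cohomology. The variables needed for this lie in nonnegative cohomological degrees, so they neither lower the depth nor destroy points.

Adjoining variables to kill cocycles goes back to Tate and Sullivan, and the viewpoint is close to Toën's affine stacks [To].

## 2. Killing cohomology

A *cdga* is a graded-commutative differential graded algebra $C=\bigoplus_{i\ge0}C^i$ whose differential has degree $+1$. Thus $H^0(C)$ is a subring of $C$. A cdga *over $R$* is one with a ring map $R\to H^0(C)$.

An *elementary extension* of $C$ is a cdga $C[t_\alpha\mid dt_\alpha=z_\alpha]$, where the $z_\alpha\in C$ are homogeneous cocycles of positive degree. The variable $t_\alpha$ has degree $\deg z_\alpha-1\ge0$. It is a polynomial variable if this degree is even, and an exterior variable if it is odd.

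A *cell extension* is the union of a sequence of elementary extensions. A *hull* of $C$ is a cell extension $C'$ with $H^{>0}(C')=0$. For a hull, $H^0(C')\to C'$ is a quasi-isomorphism.

Adjoin one variable for every homogeneous cocycle of positive degree, repeat this countably many times, and take the union. The result is a hull $C^\infty$. The construction $C\mapsto C^\infty$ is a functor, and it commutes with filtered direct limits.

**Lemma 2.1.** *Let $C'$ be a cell extension of a cdga $C$ over $R$.*

(a) *Every map $C\to D$ to a cdga with $H^{>0}(D)=0$ extends to $C'$.*

(b) *Let $P$ be a bounded complex of flat $R$-modules with $H^i(P\otimes_RC)=0$ for $i<n$. Then $H^i(P\otimes_RC')=0$ for $i<n$, and $H^n(P\otimes_RC)\to H^n(P\otimes_RC')$ is injective.*

(c) *If $C\to D$ is a quasi-isomorphism, so is $C'\to C'\otimes_CD$.*

*Proof.* By induction and passage to the union, we may assume that $C'$ is an elementary extension.

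For (a), the image of $z_\alpha$ in $D$ is a coboundary. Send $t_\alpha$ to a primitive of it.

For (b) and (c), let $F_j\subseteq C'$ be the $C$-span of the monomials of length at most $j$ in the $t_\alpha$. These subcomplexes exhaust $C'$, and $F_0=C$. Each $F_j/F_{j-1}$ is a direct sum of shifts $C[-a]$ with $a\ge0$, one for each monomial of length $j$. Hence $H^i(P\otimes(C'/C))=0$ for $i<n$, and the long exact sequence gives (b). The map in (c) is a quasi-isomorphism on each $F_j/F_{j-1}$, which proves (c). ∎

Write $T\approx T'$ if there are algebra maps in both directions over the base ring under discussion. Such algebras give the same kernel of $M\to T\otimes M$ for every module $M$.

By (a), any two hulls of $C$ have equivalent $H^0$. If $C\to D$ is a quasi-isomorphism, then $C^\infty\otimes_CD$ is a hull of $D$ by (c). Therefore
$$H^0(C^\infty)\approx H^0(D^\infty).\tag{2.1}$$

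For a ℚ-scheme $X$, let $A(X)$ be the Thom–Whitney totalization of the cosimplicial ring of global sections of the Godement resolution of $\mathcal O_X$ [NA]. We need only the following standard facts:

- $A$ is a contravariant functor to cdgas.
- $H^0(A(X))=\Gamma(X,\mathcal O_X)$.
- $A(X)$ naturally represents $R\Gamma(X,\mathcal O_X)$ as a complex of $\Gamma(X,\mathcal O_X)$-modules.

The existence of this strictly commutative model uses characteristic zero.

**Definition.** $B(X)=H^0\big(A(X)^\infty\big)$.

**Lemma 2.2.** *Let $X$ be a quasi-compact separated $R$-scheme.*

(a) *An $R$-morphism $\operatorname{Spec}T\to X$ gives an $R$-algebra map $B(X)\to T$.*

(b) *If $S$ is flat over $R$, then $B(X_S)\approx S\otimes_RB(X)$ over $S$.*

(c) *If $S=\varinjlim S_\lambda$ is a filtered limit of $R$-algebras, then $B(X_S)\approx\varinjlim B(X_{S_\lambda})$ over $S$.*

*Proof.* For (a), apply Lemma 2.1(a) to $A(X)\to A(\operatorname{Spec}T)$.

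For (b), the cdga $S\otimes A(X)^\infty$ is a hull of $S\otimes A(X)$. The map $S\otimes A(X)\to A(X_S)$ is a quasi-isomorphism by flat base change. Now use (2.1).

For (c), the map $\varinjlim A(X_{S_\lambda})\to A(X_S)$ is a quasi-isomorphism, as a finite Čech complex shows. Use (2.1) again. ∎

## 3. Proof of Theorem A

We use two geometric inputs.

**Resolution** (Hironaka; Temkin [Te]). Every integral Noetherian excellent ℚ-scheme has a projective resolution of singularities, and log resolutions exist.

**Vanishing.** If $(R,\mathfrak m)$ is an excellent local domain and $Y$ is a regular alteration, then
$$H^i_{\mathfrak m}\big(R\Gamma(Y,\mathcal O_Y)\big)=0\qquad(i<\dim R).\tag{3.1}$$
After completing $R$, this is the local dual of the Grauert–Riemenschneider vanishing $H^{>0}(Y,\omega_Y)=0$. Murayama [Mu, Theorem B] deduces that vanishing, in this generality, from the classical vanishing theorems for varieties.

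We also need a standard criterion.

**Lemma 3.1.** *Let $R$ be a catenary Noetherian local domain. Let $M$ be a module with $H^i_{\mathfrak p}(M_{\mathfrak p})=0$ for all primes $\mathfrak p$ and all $i<\operatorname{ht}\mathfrak p$. If $x_1,\dots,x_d$ is a system of parameters, then each $x_{j+1}$ is a nonzerodivisor on $M_j=M/(x_1,\dots,x_j)M$.*

*Proof.* Assume inductively that $H^i_{\mathfrak p}((M_j)_{\mathfrak p})=0$ for $i<\operatorname{ht}\mathfrak p-j$. Then every associated prime of $M_j$ has height at most $j$ and contains $x_1,\dots,x_j$. The ideal $(x_1,\dots,x_{j+1})$ has height $j+1$, so $x_{j+1}$ lies in none of these primes. It is therefore a nonzerodivisor on $M_j$. The long exact sequence for multiplication by $x_{j+1}$ gives the inductive hypothesis for $j+1$. ∎

**Proof of (1).** Fix a prime $\mathfrak p$. Let $P$ be the extended Čech complex of $R_{\mathfrak p}$ on generators of $\mathfrak p$. By (3.1), the complex $P\otimes A(Y)$ has no cohomology below degree $\operatorname{ht}\mathfrak p$. By Lemma 2.1(b), the same holds for $P\otimes A(Y)^\infty\simeq P\otimes B(Y)$. So Lemma 3.1 applies to every localization of $B(Y)$.

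Choose $y\in Y$ over $\mathfrak p$. Lemma 2.2(a) gives an $R$-algebra map $B(Y)\to\kappa(y)$. Hence $B(Y)\otimes\kappa(\mathfrak p)\ne0$, which completes the proof of (1).

**Proof of (2).** Fix an algebraic closure $\Omega$ of $\operatorname{Frac}R$. Consider alterations $Y$ equipped with an $R$-morphism $\operatorname{Spec}\Omega\to Y$. There is at most one compatible morphism between two of them. Any two are dominated by a third, namely the closure of the image of $\operatorname{Spec}\Omega$ in their product. So they form a directed system, and we put
$$R^\natural=\varinjlim_YB(Y).$$

The regular $Y$ are cofinal. Being locally big CM passes to filtered limits of algebras, so $R^\natural$ is locally big CM. The spectra of the finite extensions of $R$ in $\Omega$ belong to the system, which gives a map $R^+\to R^\natural$.

Let $R\to S$ be a map of excellent domains, and let $\Omega'$ be the chosen algebraic closure of $\operatorname{Frac}S$. By Chevalley's extension theorem, $R\to\Omega'$ extends to a homomorphism $V\to\Omega'$ for some valuation ring $V\supseteq R$ of $\Omega$. The valuative criterion gives compatible maps $\operatorname{Spec}V\to Y$ for all $Y$, and hence compatible maps $\operatorname{Spec}\Omega'\to Y$.

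Let $Y'$ be the reduced closure of the image of $\operatorname{Spec}\Omega'$ in $Y_S$. This is an alteration of $S$, and it is functorial in $Y$. The maps $B(Y)\to B(Y')\to S^\natural$ are compatible, so they define $R^\natural\to S^\natural$.

**Proof of (3).** Repeat the construction with $\operatorname{Frac}R$ in place of $\Omega$. For an injection $R\to S$, the maps $\operatorname{Spec}\operatorname{Frac}S\to Y$ are canonical. The resulting maps of limits therefore respect composition. ∎

For an arbitrary Noetherian local ring $R$, choose a prime $\mathfrak p$ of $\widehat R$ with $\dim\widehat R/\mathfrak p=\dim R$. Then $(\widehat R/\mathfrak p)^\natural$ is a big CM $R$-algebra.

**Example 3.2.** No assignment $R\mapsto B_R$ of big CM algebras is strictly functorial for all local maps of complete local domains. Let
$$R=\{f\in k[[x,y,z]]:f(t,0,0)=f(0,t,0)\},$$
which has parameters $z,\ xy,\ x+y$. The relation $(xy)(xz)=z(x^2y)$ gives $b\in B_R$ with $zb=xz$.

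The map $R\to k[[x,z]]$ that sets $y=0$ must send $b$ to $x$. The map $R\to k[[y,z]]$ that sets $x=0$ must send $b$ to $0$. Follow these by $(x,z)\mapsto(t,0)$ and $(y,z)\mapsto(t,0)$ respectively. The two composites $R\to k[[t]]$ agree, so $t=0$ in $B_{k[[t]]}$. This is impossible.

## 4. Proof of Theorem B

Since $N^\natural_M$ is the preimage of $0^\natural_{M/N}$, we often take $N=0$. Call $X$ a *witness* for $u\in0_M^\natural$ if $u$ dies in $B(X)\otimes M$. Any projective surjective $R$-scheme that maps to a witness is again a witness.

Over a domain, every witness receives a map from an alteration, obtained by closing up a closed point of its generic fibre. So $0^\natural_M=\ker(M\to R^\natural\otimes M)$ in that case.

### (1) Formal properties

Fibre products of witnesses show that $0^\natural_M$ is a submodule.

For idempotence, suppose that $u$ dies in $B(X)\otimes(M/0^\natural_M)$. Then $1\otimes u=\sum b_i\otimes u_i$ with $u_i\in0^\natural_M$. The fibre product of $X$ with witnesses for the $u_i$ is a witness for $u$.

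For persistence, let $R\to S$ be a ring map and let $M\to M'$ be an $R$-linear map to an $S$-module. If $X$ is a witness for $u$, then $X_S$ is a witness for the image of $u$.

For descent, let $R\to R'$ be finite and surjective on spectra. A witness over $R'$ for $1\otimes u\in R'\otimes M$ is also a witness over $R$ for $u$.

### (2) Regular base change

Call $M$ *separated* if $0^\natural_M=0$. By persistence and idempotence, it suffices to show that if $M$ is separated over $R$, then $S\otimes M$ is separated over $S$.

*Localization.* Let $S=W^{-1}R$, and let $X\subseteq\mathbb P^n_S$ be a witness for $u/1$. Let $\overline X$ be the disjoint union of the schematic closure of $X$ in $\mathbb P^n_R$ and the schemes $\operatorname{Spec}R/\mathfrak p$, for the minimal primes $\mathfrak p$ that meet $W$. Then $\overline X$ is projective and surjective over $R$, and $\overline X_S=X$. By Lemma 2.2(b), $\overline X$ is a witness for $wu$ for some $w\in W$. So $\natural$ commutes with localization, and being separated is a Zariski-local condition.

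*Étale maps.* Let $S$ be étale over $R$. For each minimal prime $\mathfrak p$, normalize $R/\mathfrak p$ in a finite field extension that splits $S\otimes\kappa(\mathfrak p)$. Let $R'$ be the product of these normalizations. It is finite over $R$. Each connected component of $\operatorname{Spec}(S\otimes R')$ is étale and birational over a component of the normal scheme $\operatorname{Spec}R'$. Hence $\operatorname{Spec}(S\otimes R')\to\operatorname{Spec}R'$ is a local isomorphism.

Put $M'=(R'\otimes M)/0^\natural_{R'\otimes M}$. This module is separated over $R'$, so $S\otimes_RM'$ is separated over $S\otimes R'$ by the localization step. The map $M\to M'$ is injective by finite descent. So $S\otimes M\to S\otimes M'$ is injective, and persistence shows that $S\otimes M$ is separated.

*Smooth maps.* Let $\sum u_ix^i\in0^\natural_{M[x]}$, the closure being taken over $R[x]$. Persistence along $x\mapsto a$ gives $\sum a^iu_i=0$ for every $a\in\mathbb Q$. By the Vandermonde determinant, all $u_i$ vanish. This settles polynomial rings. A smooth algebra is locally étale over a polynomial ring, so the smooth case follows.

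*Regular maps.* By Popescu's theorem [St, Tag 07GC], $S$ is a filtered limit of smooth $R$-algebras $S_\lambda$. Let $u\in0^\natural_{S\otimes M}$ have witness $X$. For some $\lambda$, these come from $u_\lambda\in S_\lambda\otimes M$ and a projective surjective $S_\lambda$-scheme $X_\lambda$. By Lemma 2.2(c), after increasing $\lambda$ the scheme $X_\lambda$ is a witness for $u_\lambda$. Thus $u_\lambda=0$ by the smooth case.

### (3) Regular rings, colon capturing and Briançon–Skoda

Colon capturing is immediate from Theorem A(2).

A big CM algebra over a regular local ring is faithfully flat [HH92, 6.7]. So all submodules are closed over a complete regular local ring. By persistence to the completed local rings, the same holds over every regular ring. Persistence to discrete valuation rings now gives $I^\natural\subseteq\overline I$.

For the Briançon–Skoda containment we use the argument of [MMRS]. Let $I=(f_1,\dots,f_n)\ne0$ and $z\in\overline{I^{n+k-1}}$. Choose a regular alteration $Y$ on which $I\mathcal O_Y$ is invertible. Then $z$ is a section of $I^{n+k-1}\mathcal O_Y$.

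Let $L$ be the minimal graded free resolution of $\mathbb Q[T_1,\dots,T_n]/(T)^k$. For $1\le i\le n$, the module $L_i$ is generated in degree $k+i-1$. Let $L(f)$ be the complex over $R$ obtained by substituting $f$ for $T$.

The complex $\widetilde L(n+k-1)$ of vector bundles on $\mathbb P^{n-1}$ is exact. Its pullback along $(f_1:\dots:f_n)\colon Y\to\mathbb P^{n-1}$ is an exact subcomplex of $L(f)\otimes\mathcal O_Y$. The terms of this subcomplex are $I^{n+k-1}\mathcal O_Y$ in degree zero and $I^{n-i}(L_i(f)\otimes\mathcal O_Y)$ for $i\ge1$. Hence $z$ dies in $H^0(L(f)\otimes A(Y))$. It therefore dies in
$$H^0(L(f)\otimes A(Y)^\infty)=B(Y)/I^kB(Y).$$

### (4) Parameter ideals

Let $P$ be the Koszul complex on a system of parameters generating $I$, placed in degrees $-d,\dots,0$. Let $Y$ be a regular alteration. Since $P\otimes A(Y)\simeq P\otimes R\Gamma_{\mathfrak m}A(Y)$, this complex has no negative cohomology by (3.1). Lemma 2.1(b) shows that $H^0(P\otimes A(Y))$ injects into $B(Y)/IB(Y)$. Thus
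$$IB(Y)\cap R=\ker\big(R\to H^0(P\otimes R\Gamma(Y,\mathcal O_Y))\big).$$

The right side is the Koszul–Hironaka closure $I^{\rm KH}$. By [EMRS], it is independent of $Y$, and $R$ has rational singularities if and only if $I^{\rm KH}=I$ for one, or for every, such $I$. Since $I^\natural=I^{\rm KH}$, this proves (4).

### (5) The test ideal

The duality computation below follows the pattern of [BST, MS].

*Reduction to injective hulls.* Let $E_{\mathfrak m}$ be the injective hull of $R/\mathfrak m$, for $\mathfrak m$ maximal. If $u\in0^\natural_M$ and $cu\ne0$, then some map from $M$ to some $E_{\mathfrak m}$ does not kill $cu$. Moreover, $E_{\mathfrak m}$ is an increasing union of cyclic modules, because reduced excellent local rings are approximately Gorenstein [Ho77]. Formation of $0^\natural$ commutes with filtered limits of modules. Therefore
$$\tau(R)=\bigcap_M\operatorname{Ann}0^\natural_M=\bigcap_{\mathfrak m}\operatorname{Ann}0^\natural_{E_{\mathfrak m}}.$$
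By (2), we may assume that $(R,\mathfrak m)$ is local, of dimension $d$. Put $\omega=R(K_R)$ and $E=H^d_{\mathfrak m}(\omega)\cong E_{\mathfrak m}$.

*Three maps.* Let $\Delta\ge0$ be such that $K_R+\Delta$ is ℚ-Cartier. Such a $\Delta$ exists: choose $K_R\le0$ and take $\Delta=-K_R$. Let $\pi\colon Y_0\to\operatorname{Spec}R$ be a log resolution, and put
$$D=\pi^*(K_R+\Delta),\qquad\mathcal L=\mathcal O_{Y_0}(\lfloor D\rfloor).$$
A multiple of $D$ is principal. So the regular alterations $\rho\colon Y\to Y_0$ on which $\rho^*D=\operatorname{div}(g)$, for some rational function $g$, are cofinal. Fix one and write $B=B(Y)$. In the derived category of $R$ we have maps
$$\omega\longrightarrow R\Gamma(Y_0,\mathcal L)\xrightarrow{\ g\ }R\Gamma(Y,\mathcal O_Y)\longrightarrow B.$$
Let $\alpha,\beta,\gamma$ be the induced maps on $H^d_{\mathfrak m}$.

By local and Grothendieck duality, $\alpha$ is Matlis dual to the inclusion $\mathcal J(R,\Delta)=\Gamma(Y_0,\omega_{Y_0}\otimes\mathcal L^{-1})\subseteq R$. So $\operatorname{Ann}\ker\alpha=\mathcal J(R,\Delta)$.

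The map $\beta$ is injective. Indeed, $(Y_0,\{D\})$ is klt, so all coefficients of $K_{Y/Y_0}-\rho^*\{D\}$ exceed $-1$ [Ko, 2.42–2.43]. This divisor is integral, so it is effective. Hence $\mathcal O_Y(\rho^*D)\subseteq\rho^*\mathcal L\otimes\omega_{Y/Y_0}$. The Grothendieck trace, divided by $\deg\rho$, then splits $\mathcal L\to R\rho_*\mathcal O_Y(\rho^*D)$.

The map $\gamma$ is injective by (3.1) and Lemma 2.1(b).

*Conclusion.* The composite $\omega\to B$ is $a\mapsto ga$. It factors through the map $\mu\colon\omega\otimes B\to B$ given by $a\otimes b\mapsto gab$. Since $H^d_{\mathfrak m}(\omega\otimes B)=E\otimes B$, we get
$$\ker(E\to E\otimes B)\subseteq\ker(\gamma\beta\alpha)=\ker\alpha.\tag{4.1}$$
Taking the union over $Y$ gives $\mathcal J(R,\Delta)\subseteq\tau(R)$.

Now suppose $\Delta=0$. At a prime where $\omega$ is free with generator $a$, the function $ga$ is a unit on the corresponding localization of $Y$. So $\mu$ is an isomorphism there. The kernel and cokernel of $\mu$ are thus supported in dimension at most $d-2$, and $H^d_{\mathfrak m}(\mu)$ is an isomorphism. Equality holds in (4.1), and $\tau(R)=\mathcal J(R)$.

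### (6) The intrinsic description

Suppose that $R\to S\to R'$ is as in the statement. Taking $T=S^\natural$ gives $z\in(IS)^\natural$. Persistence and finite descent then give $z\in I^\natural$.

For the converse we use a section ring, as is done with Rees algebras in [MS, Sc], but we make its irrelevant ideal have large height.

Let $z\in IB(Y)$, with $Y$ a regular alteration. This relation involves only finitely many of the adjoined variables. So $z\in IH^0(C)$ for a sub-cdga
$$C=A(Y)[t_1,\dots,t_s]\subseteq A(Y)^\infty,$$
in which each $dt_j$ involves only earlier variables. Choose $n\ge1$ with $\deg dt_j\le n$ for all $j$.

Put $R'=\Gamma(Y,\mathcal O_Y)$. This is a complete local domain, finite over $R$. Let $G$ be the section ring of a very ample line bundle on $Y\times\mathbb P^{n+1}$. It is an excellent normal graded domain with $G_0=R'$, and the ideal $\mathfrak b=G_{>0}$ has height $n+2$. Let $S$ be the completion of $G$ at its homogeneous maximal ideal. Then $S$ is a domain, and we have local maps $R\to S\to S/\mathfrak bS=R'$.

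Let $T$ be any big CM $S$-algebra, and put $U=\operatorname{Spec}T\setminus V(\mathfrak bT)$. The ideal $\mathfrak bS$ contains $n+2$ elements of a system of parameters, so $H^i_{\mathfrak b}(T)=0$ for $i<n+2$. Hence
$$H^0(U,\mathcal O_U)=T,\qquad H^i(U,\mathcal O_U)=0\quad(1\le i\le n).$$
The morphism $U\to\operatorname{Proj}G\to Y$ gives a map $A(Y)\to A(U)$. By the vanishing just noted, it extends over $t_1,\dots,t_s$ in turn. We obtain an $R$-algebra map $H^0(C)\to T$, and so $z\in IT$. ∎

## 5. Proof of Theorem C

We call the grading that comes from $R$ the *weight*, to distinguish it from cohomological degree.

**Step 1: a model for the punctured spectrum.** Choose homogeneous parameters $x_1,\dots,x_d$. Put
$$J=R[y_1,\dots,y_d]\big/\big(\textstyle\sum x_iy_i-1\big),\qquad D=\Omega^\bullet_{J/R},$$
where $y_i$ has weight $-\deg x_i$. Then $D$ is a weight-graded cdga over $R$.

Each $J[1/x_i]$ is a polynomial ring over $R[1/x_i]$. By the Poincaré lemma, $R[1/x_i]\to D[1/x_i]$ is a quasi-isomorphism. Also $R\Gamma_{\mathfrak m}D=0$, because the $x_i$ generate the unit ideal of $J$. So $D$ computes the cohomology of the structure sheaf of $\operatorname{Spec}R\setminus\{\mathfrak m\}$. Since $R$ is Cohen–Macaulay, the only nonzero cohomology groups are
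$$H^0(D)=R,\qquad H^{d-1}(D)=H^d_{\mathfrak m}(R).$$

**Step 2: killing the classes of weight $-1$.** Choose cocycles $\eta_1,\dots,\eta_s$ of weight $-1$ whose classes form a basis of $H^{d-1}(D)_{-1}$. Put
$$D'=D[t_1,\dots,t_s\mid dt_j=\eta_j],$$
where each $t_j$ has degree $d-2\ge1$ and weight $-1$. Let $C\subseteq D'$ be the part of weight $\ge0$. It is a cdga over $R$.

The quotient $Q=D'/C$ is the negative-weight part of $D'$, and its terms are $\mathfrak m$-power torsion. Since $R\Gamma_{\mathfrak m}D'=0$, we have
$$H^i_{\mathfrak m}(C)=H^{i-1}(Q).$$
Under this identification, $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(C)$ is the natural map $H^{d-1}(D)\to H^{d-1}(Q)$. It kills the $\eta_j$ and all classes of nonnegative weight.

**Step 3: $C$ has full depth.** We claim that $H^i(Q)=0$ for $i\le d-2$.

Filter $D'$ by the length of monomials in the $t_j$, as in Lemma 2.1. The quotient $D'/F_1$ lies in degrees at least $2(d-2)$, and $2(d-2)\ge d-1$ because $d\ge3$. So it suffices to show that $H^i(F_1)$ vanishes in negative weights for $i\le d-2$. Consider the exact sequence
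$$H^i(D)\to H^i(F_1)\to\bigoplus_jH^{i-d+2}(D)\,t_j\xrightarrow{\ \partial\ }H^{i+1}(D).$$
In negative weights and for $i\le d-2$, the first term is zero. The third term is zero unless $i=d-2$, in which case it is $\bigoplus_j\mathbb C\,t_j$. On that space $\partial$ is injective, because $\partial t_j=[\eta_j]$. This proves the claim.

It follows that $H^i_{\mathfrak m}(C)=0$ for $i<d$. For a prime $\mathfrak p\ne\mathfrak m$, the cdga $C_{\mathfrak p}=D'_{\mathfrak p}$ is a cell extension of $D_{\mathfrak p}\simeq R_{\mathfrak p}$. By Lemma 2.1(b), $H^i_{\mathfrak p}(C_{\mathfrak p})=0$ for $i<\operatorname{ht}\mathfrak p$.

**Step 4: passing to a ring.** A ℂ-point of $J$ defines a cdga map $D'\to\mathbb C$ that is zero in positive degrees. Project $C$ onto its weight-zero part and then apply this map. The result is a cdga map $C\to\mathbb C$ that kills $\mathfrak m$. By Lemma 2.1(a), it extends to $C^\infty$.

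Thus $B_0=H^0(C^\infty)$ satisfies $\mathfrak mB_0\ne B_0$. By Step 3 and Lemmas 2.1(b) and 3.1, $(B_0)_{\mathfrak m}$ is big CM over $R_{\mathfrak m}$. Its $\mathfrak m$-adic completion $B$ is big CM over $\widehat R$ [BH, Corollary 8.5.3]. The map $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(B)$ factors through $H^d_{\mathfrak m}(C)$, so Step 2 gives the main assertion.

**Consequence (1).** The cone over a smooth cubic surface has rational singularities. For the Fermat cubic, the class $[x^2/(yzw)]\in H^3_{\mathfrak m}(R)$ is nonzero and has weight $-1$. It dies in $H^3_{\mathfrak m}(B)$. Equivalently, $x^2\in(y,z,w)B$.

**Consequence (2).** Let $R_j=\mathbb C[x,y,z]_{3j}$. The class $[(xyz)^2/(x^3y^3z^3)]$ has weight $-1$. Since $x^3,y^3,z^3$ is a regular sequence on $B$, its vanishing means that
$$(xyz)^2\in(x^3,y^3,z^3)B.\tag{5.1}$$
The ring $\mathbb C[[x,y,z]]$ is another big CM $\widehat R$-algebra. Suppose that both map to a big CM $\widehat R$-algebra $T$. Then $x^3,y^3,z^3$ is $T$-regular, and hence so is $x,y,z$. Multiplication by $(xyz)^2$ therefore embeds the nonzero ring $T/(x,y,z)T$ in $T/(x^3,y^3,z^3)T$. This contradicts (5.1).

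Tensor products of rational seeds are seeds [DRG]. So these two algebras cannot both be rational seeds. ∎

Relation (5.1) is the one in Roberts's example on solid closure [Ro94], which also appears in [AS]. Over the Veronese subring, it holds even in a big CM algebra.

## 6. Proof of Theorem D

As in the earlier sections, the main step is to map a cohomology complex to an ordinary module. Here the module comes from the following theorem of Ambro and Fujino.

**Vanishing** [Fu, Theorem 6.3(ii)]. *Let $h\colon W\to Z$ and $q\colon Z\to Z'$ be projective morphisms of complex varieties, with $W$ smooth. Let $\Xi$ be a ℚ-divisor on $W$ with simple normal crossing support and coefficients in $[0,1]$. Let $G$ be a Cartier divisor such that $G-K_W-\Xi$ is ℚ-linearly equivalent to the pullback of a $q$-ample ℚ-divisor. Then $R^iq_*(h_*\mathcal O_W(G))=0$ for $i>0$.*

**Step 1: a criterion.** Fix a maximal ideal $\mathfrak m$ of $R$, and let $\widehat R$ be the completion at $\mathfrak m$. After shrinking $\operatorname{Spec}R$, take an index-one cover $R\subseteq R'$. Thus $R'$ is a normal domain, Galois over $R$ and étale in codimension one, and $\omega_{R'}=R'\theta$ for some $\theta$. By [KM, Proposition 5.20] and the Galois action, it suffices to show that $R'$ is log canonical at one maximal ideal over $\mathfrak m$.

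Choose $0\ne c\in R$ such that $R'_c$ is smooth. Let $Y\to\operatorname{Spec}R'$ be a log resolution of $\operatorname{div}(c)$, obtained by blowing up centres over $V(c)$. Put $F=\operatorname{div}_Y(c)_{\rm red}$. There is an effective divisor $\Theta$, supported in $F$, with $-\Theta$ ample. Put
$$\mathcal C=R\Gamma(Y,\mathcal O_Y(-F)),\qquad I=H^0(\mathcal C)\subseteq R'.$$

Let $\mathfrak a$ be the ideal of those $u\in R'$ for which multiplication $u\colon I\to R'$ is induced by a morphism $\mathcal C\to R'$ in $D(R')$. Given such a morphism, compose it with $R'\cong\omega_{R'}\to\omega_{R'}^\bullet[-\dim R]$. Grothendieck duality turns the composite into a section of $\omega_Y(F)$, which equals $u\theta$ where $c\neq0$. So $u\theta\in\Gamma(Y,\omega_Y(F))$. It follows that $R'$ is log canonical outside $V(\mathfrak a)$.

Put $\widehat{R'}=R'\otimes_R\widehat R$. The complex $\mathcal C$ has bounded coherent cohomology, so the formation of $\mathfrak a$ commutes with this flat base change. It therefore suffices to construct a morphism $\mathcal C\to\widehat{R'}$ in $D(R')$ that acts on $I$ as multiplication by an element outside the Jacobson radical of $\widehat{R'}$.

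**Step 2: mapping $\mathcal C$ to a module.** Let $S'$ be the normalization of $S$ in a compositum of $\operatorname{Frac}S$ and $\operatorname{Frac}R'$. Then $R'\subseteq S'$. Let $Z$ be the closure of $\operatorname{Spec}S'_c$ in $Y\times_{R'}S'$. The pullback of $-\Theta$ to $Z$ is ample over $\operatorname{Spec}S'$.

Choose a projective resolution $h\colon W\to Z$, and let $\rho\colon W\to\operatorname{Spec}S$ be the induced map. Write
$$K_W+\Delta_W=\rho^*(K_S+\Delta).$$
We may assume that $\operatorname{Supp}\Delta_W\cup\operatorname{Supp}\operatorname{div}_W(c)$ has simple normal crossings. All coefficients of $\Delta_W$ are at most $1$, because $(\operatorname{Spec}S,\Delta)$ is log canonical.

Let $P$ be the sum of the components of $\Delta_W$ that have coefficient $1$ and do not lie in $\operatorname{div}_W(c)$. Put
$$G=P-\lfloor\Delta_W\rfloor,\qquad M=\Gamma(W,\mathcal O_W(G))\subseteq\operatorname{Frac}S'.$$
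Write $F_W$ and $\Theta_W$ for the pullbacks of $F$ and $\Theta$. For small rational $\varepsilon>0$, the divisor $\Xi=P+\{\Delta_W\}+\varepsilon\Theta_W$ has coefficients in $[0,1]$, and
$$G-K_W-\Xi=-\rho^*(K_S+\Delta)-\varepsilon\Theta_W.$$
The right side is the pullback of a ℚ-divisor on $Z$ that is ample over $\operatorname{Spec}S'$. The vanishing theorem gives $R\Gamma(Z,h_*\mathcal O_W(G))=M$.

The only negative coefficients of $G$ equal $-1$, and they occur on components of $\operatorname{div}_W(c)$. So $G\ge-F_W$. Pullback to $Z$ now gives a morphism
$$\mathcal C\longrightarrow R\Gamma(Z,h_*\mathcal O_W(G))=M$$
in $D(R')$, which is the inclusion $I\subseteq M$ on $H^0$.

**Step 3: trace and purity.** Consider a prime divisor of $\operatorname{Spec}S'$ with ramification index $e$, lying over a divisor that has coefficient $\delta\in[0,1]$ in $\Delta$. Its coefficient in $\Delta_W$ is $e\delta-(e-1)$, so its coefficient in $G$ is at most $e-1$. Hence $M$ lies in the inverse different of $S'$ over $S$. That is, $\operatorname{Tr}_{S'/S}(M)\subseteq S$.

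Let $E$ be the injective hull of $R/\mathfrak m$. By purity, $E\to E\otimes_RS$ is injective. Matlis duality gives an $R$-linear map $\psi\colon S\to\widehat R$ with $\psi(1)=1$. Define an $R'$-linear map
$$\Phi\colon M\to\operatorname{Hom}_R(R',\widehat R),\qquad\Phi(v)(r)=\psi\big(\operatorname{Tr}_{S'/S}(rv)\big).$$

Since $R'/R$ is étale in codimension one, the target is the free $\widehat{R'}$-module generated by $\operatorname{Tr}_{R'/R}$. Write the functional $r\mapsto\psi(\operatorname{Tr}_{S'/S}r)$ as $u\cdot\operatorname{Tr}_{R'/R}$, with $u\in\widehat{R'}$. The composite $\mathcal C\to M\to\widehat{R'}$ then acts on $I$ as multiplication by $u$.

Evaluating the functional at $r=1$ gives
$$\operatorname{Tr}_{R'/R}(u)=[\operatorname{Frac}S':\operatorname{Frac}S],$$
which is a unit. The trace is a sum of Galois conjugates, so it maps the Jacobson radical of $\widehat{R'}$ into $\mathfrak m\widehat R$. Hence $u$ is not in that radical, and Step 1 completes the proof. ∎
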